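# The Kazhikhov–Smagulov condition is sharp: blow-up of the kinetic energy in zero Mach number flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known large-data existence theorems for the Kazhikhov–Smagulov model, and for heat-conducting gases at zero Mach number, restrict the density oscillation or tie the viscosity to the diffusivity. We show that the underlying energy bound is false without a restriction. Above an explicit threshold there are smooth solutions whose kinetic energy tends to infinity in finite time, although the initial energy and the $L^1_tL^2_x$ norm of the force are arbitrarily small. For the full Kazhikhov–Smagulov model with constant viscosity we prove global existence everywhere below this threshold, which is exactly the 1977 condition $\theta(M-m)<2\mu$.

## 1. Introduction

In a smooth bounded domain $\Omega\subset\mathbb R^3$ consider
$$\partial_t\rho+\operatorname{div}(\rho V)=0,\qquad \rho(\partial_tV+V\cdot\nabla V)-\operatorname{div}(2\mu(\rho)\mathbb DV)+\nabla p=\rho f,\qquad \operatorname{div}V=-\Delta\varphi(\rho).$$
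Here $\mu$ and $\varphi$ are smooth, with $\mu>0$ and $\varphi'>0$. We write $\mathbb D$ and $\mathbb A$ for the symmetric and antisymmetric parts of the gradient. The choice $\varphi=\theta\log\rho$ is the full Kazhikhov–Smagulov model of miscible fluids. The choice $\varphi=-\kappa/\rho$ is the zero Mach number limit of a perfect gas with temperature $1/\rho$ and Prandtl number $\mu/\kappa$.

Fix $0<m<M$. All densities take values in $[m,M]$. Define $\beta$ by $\beta'(s)=s\varphi'(s)$ and $\beta(m)=0$. With $v=V+\nabla\varphi(\rho)$ and a new pressure, the system reads
$$\partial_t\rho+v\cdot\nabla\rho=\Delta\beta(\rho),\qquad \operatorname{div}v=0,\tag{1}$$
$$\mathcal L_\rho v+\rho\, v\cdot\nabla v+\nabla p+\operatorname{div}\mathcal K(\rho)=\rho f,\tag{2}$$
where
$$(\mathcal L_\rho v)_i=\rho\,\partial_tv_i-\partial_j\big(2\mu\,(\mathbb Dv)_{ij}\big)-\partial_j\beta\,(\partial_jv_i-\partial_iv_j),\qquad \mathcal K(\rho)=(\beta'-2\mu')\varphi'\,\nabla\rho\otimes\nabla\rho .$$
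As in [KSo], we impose $v=0$ and $\partial_\nu\rho=0$ on $\partial\Omega$.

### Previous results

- Kazhikhov and Smagulov [KS, AKM] took $\beta=\theta(\rho-m)$ and $\mu$ constant, and dropped $\mathcal K$. They obtained global weak solutions when $\theta(M-m)<2\mu$.
- For the full system, strong solutions exist locally in time, and globally for small data [BdV, DL, Z]. In two dimensions, global solutions exist for small diffusivity [Se] or nearly constant density [L, §8.8]. Lions left open the three-dimensional case and the removal of the smallness assumption.
- Global weak solutions exist if $\beta'=2\mu'$ [BES, Li]. On the torus, Bresch, Giovangigli and Zatorska [BGZ] treated a class of laws with $\beta'=2k\mu'$, $0<k<1$. They also treated general laws subject to three inequalities, which cover nearly constant densities.
- Kacedan and Soga [KSo] treated the full Kazhikhov–Smagulov model in bounded domains, assuming $\min\mu>\frac\theta2(M-m)+C_\Omega\frac{M^2}{m}(\theta+\max\mu')$.

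To our knowledge, it was not known whether the energy bound requires any restriction at all.

### New results

**Theorem 1.** Let $\Omega$ be a ball and suppose that
$$\beta(M)>2\mu(M).\tag{3}$$
For every $\varepsilon>0$ there are $T\in(0,\varepsilon)$ and a solution $(\rho,v,p,f)$ of (1)–(2), smooth on $[0,T)\times\overline\Omega$, such that $m\le\rho\le M$, $v(0)=0$, and
$$\|\nabla\rho(0)\|_{L^2}+\int_0^T\|f\|_{L^2}\,dt<\varepsilon,\qquad \lim_{t\to T}\|v(t)\|_{L^2}=\infty .$$

Since $\int\rho|V|^2=\int\rho|v|^2+\int\rho|\nabla\varphi(\rho)|^2$, the physical kinetic energy starts small and tends to infinity.

**Theorem 2.** Let $\Omega$ be any smooth bounded domain. Let $\mu=\mu_0+c\beta$ with $c<\frac12$, for instance $\mu$ constant. Suppose that
$$\beta(s)<2\mu(s)\quad\text{and}\quad \beta(s)<\tfrac32 s\beta'(s)\qquad\text{on }[m,M].\tag{4}$$
For all $\rho_0\in H^1$ with $m\le\rho_0\le M$, $v_0\in L^2_\sigma$ and $f\in L^1_{\rm loc}([0,\infty);L^2)$, there is a global weak solution such that, with $C$ independent of $T$,
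$$\sup_{t\le T}\|(v,\nabla\rho)\|_{L^2}^2+\int_0^T\|(\nabla v,\nabla^2\rho)\|^2_{L^2}\le C\Big(\|(v_0,\nabla\rho_0)\|^2_{L^2}+\|f\|^2_{L^1(0,T;L^2)}\Big).\tag{5}$$

Weak solutions are understood as in [KSo]: (1) holds almost everywhere, and the conservative form of (2) is tested against solenoidal fields. The conditions (4) correspond to the first two inequalities of [BGZ]. Their third is not needed here.

**Corollary.** Let $\mu$ be constant.

1. The full Kazhikhov–Smagulov model has global weak solutions satisfying (5) if $\theta(M-m)<2\mu$. Its energy can blow up if $\theta(M-m)>2\mu$.
2. For the gas, the energy can blow up whenever the temperature ratio $M/m$ exceeds $e^{2\mu/\kappa}$. This threshold is sharp for Prandtl numbers $\mu/\kappa\le\frac34$.

**Scope.** For the Navier–Stokes equations, with constant or variable density, a force in $L^1_tL^2_x$ keeps the energy bounded. Theorem 1 therefore describes a different phenomenon from the recent Navier–Stokes singularities (see [LR]). It excludes every entropy inequality of the form $\mathcal E'\le C(1+\mathcal E)(1+\|f\|_{L^2})$ with $\mathcal E\ge c\|v\|_{L^2}^2$. We do not claim blow-up with $f=0$ or $f\in L^2_tL^2_x$. We also do not exclude weak solutions that separate from the classical solution before time $T$.

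### Idea of the proof

Under (3), diffusion increases the energy of a Rankine vortex with a light core. The gain is a bounded factor, because diffusion uses up the density contrast. We show that inviscid motion, steered by an arbitrarily small force, can transfer the energy of the spent vortex to a new vortex made of fresh fluid. Repeating this cycle amplifies energy without bound. Infinitely many such engines are then placed at shrinking scales.

The transfer result is inspired by Shnirelman's $L^2$-controllability of parallel flows of a homogeneous fluid [Sh2], though its proof is different. We also use Brenier's link between multi-fluid flows and thin layers [Br], and Shnirelman's approximation of flows by permutations of squares [Sh1].

## 2. Preliminaries

Constants may depend on $m,M,\mu,\varphi$. We modify $\beta$ outside $[m,M]$ so that it is smooth on $\mathbb R$, with bounded derivatives and $\inf\beta'>0$.

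If (1) holds and $v$ vanishes on the boundary or decays, integration by parts gives
$$\int v\cdot(\mathcal L_\rho v+\rho\, v\cdot\nabla v)=\frac d{dt}\int\frac{\rho|v|^2}2+Q_\rho(v),\qquad Q_\rho(v)=\int(2\mu-\beta)|\mathbb Dv|^2+\beta|\mathbb Av|^2.\tag{6}$$

We use the following standard facts about $\partial_t\rho+u\cdot\nabla\rho=\Delta\beta(\rho)$, with $u$ smooth and solenoidal; see [LSU] for the regularity theory. *Diffusion* means the case $u=0$.

**(P1)** The comparison principle holds. The $L^1$ distance between two solutions with the same drift does not increase.

**(P2)** If $|\partial_t^i\nabla^ku|\le C_{ik}\lambda^{1+2i+k}$ in a backward parabolic cylinder of radius $1/\lambda$, then $|\nabla^k\rho|\le C_k\lambda^k$ at its vertex. Each $C_k$ depends on finitely many $C_{ik}$. This holds up to a Neumann boundary, and up to the initial time where the datum obeys such bounds.

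**(P3)** Suppose data on domains exhausting $\mathbb R^3$ converge weakly-$*$. Then their diffusions converge in $C^\infty_{\rm loc}$ for $t>0$, and up to $t=0$ where the data converge smoothly.

This follows from (P2) and uniqueness of bounded solutions. For uniqueness, $w=\int_0^t(\beta(\rho_1)-\beta(\rho_2))$ solves $\partial_tw=\alpha\Delta w$ with $\alpha$ bounded and positive, so $w=0$.

**(P4)** Replace $\Delta\beta$ by $A^{-1}\Delta\beta$. Let the drift and the datum be bounded in every $C^k$, on a bounded time interval. As $A\to\infty$, the solution stays bounded in each $C^k$, and its difference from the transported datum tends to zero in each $C^k$.

This is the usual energy estimate in uniformly local Sobolev spaces near the support of $u$, combined with (P2) away from it.

In Sections 3–6 everything is axisymmetric. We use cylindrical coordinates $(r,\vartheta,z)$ and put $y=r^2/2$. A *swirl* is a field parallel to $e_\vartheta$. A *poloidal* field has no $e_\vartheta$ component. Swirls do not affect the density. Poloidal incompressible flows are the flows that preserve $dy\,dz$.

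## 3. A control problem

In Sections 3–5 all objects are $1$-periodic in $z$. We write $\|\cdot\|$ and $\|\cdot\|_1$ for the $L^2$ and $L^1$ norms with respect to $dy\,dz$ over one period. A *smooth density* has bounded derivatives of all orders.

A *program* is a finite sequence of steps acting on a pair $(\rho,U)$. Its cost is the sum of the costs of its steps, which are of three kinds.

- **Fast step.** $U$ is smooth, solenoidal and compactly supported in $\{r>0\}$, with zero axial flux. The pressure $p$ is smooth and compactly supported, and $\partial_t\rho+U\cdot\nabla\rho=0$. The cost is $\int\|\rho(\partial_tU+U\cdot\nabla U)+\nabla p\|\,dt$.
- **Slow step.** The density diffuses and $U=\rho^{-1/2}G$, where $G=g(t,r)e_\vartheta$ is smooth and compactly supported. The cost is $\int\|\mathcal L_\rho U\|\,dt$.
- **Kick.** The velocity jumps from $U^-$ to $U^+$, at cost $M\|U^+-U^-\|$.

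These are the two regimes of (2) for $v=AU$ with $A$ large. In a slow step, $\rho\,U\cdot\nabla U=-g^2r^{-1}e_r$ is a gradient even when $\rho$ depends on $z$.

A *state* is a pair $S=(\rho,U)$ depending only on $y$, with $\rho$ measurable and $U=U_\vartheta e_\vartheta+U_ze_z\in L^2$. Its energy is $\frac12\int\rho|U|^2dy$. We write
$$\Gamma=rU_\vartheta,\qquad b=\rho\Gamma^2 .$$

For states $S=(\rho,U)$ and $S'=(\rho',U')$, let $d(S,S')$ be the infimum of the numbers $c$ with the following property.

> For every $\varepsilon>0$ there is $\delta>0$ such that, for every smooth density $\tilde\rho(y,z)$ with $\|\tilde\rho-\rho\|_1<\delta$, some program of cost at most $c$ leads from $(\tilde\rho,U)$ to a pair $(\tilde\rho',U')$ with $\|\tilde\rho'-\rho'\|_1<\varepsilon$.

Three properties follow directly. The triangle inequality holds. We have $d(S,S')\le M\|U-U'\|$ when the densities agree. Finally,
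$$d(S,S')\le\liminf_k d(S,S_k')\quad\text{if }\ \|\rho_k'-\rho'\|_1+\|U'_k-U'\|\to0.\tag{7}$$

For a fixed fast step, the cost and the final density depend continuously on the initial density in $L^1$. When we bound $d$ using fast steps, we may therefore start exactly from the density of $S$.

## 4. Moving energy at no cost

### 4.1. Two interpenetrating fluids

A *two-fluid motion* starting from a density $\rho(y)$ consists of the following functions of $(t,y)$ on a finite time interval.

- Smooth functions $u_1,u_2,h$, compactly supported in $y>0$. We put $D_i=\partial_t+u_i\partial_y$.
- Smooth $c_1,c_2\ge0$ with $c_1+c_2=1$ and $\partial_tc_i+\partial_y(c_iu_i)=0$.
- Functions $\rho_i,\Gamma_i$ with $D_i\rho_i=D_i\Gamma_i=0$. Here $\rho_i(0)=\rho$, and $\Gamma_i$ is bounded and compactly supported in $y>0$.

Both fluids slide along the surfaces $z=h+\text{const}$, whose normal is $\mathbf n=e_z-(\partial_rh)e_r$. Their velocities and inertial forces are
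$$W_i=(D_ir)e_r+\frac{\Gamma_i}re_\vartheta+(D_ih)e_z,\qquad F_i=\rho_i\Big[\Big(D_i^2r-\frac{\Gamma_i^2}{r^3}\Big)e_r+(D_i^2h)e_z\Big].$$
For a pair $X=(X_1,X_2)$ put $\|X\|_c^2=\sum_i\int c_i|X_i|^2dy$.

**Lemma 3.** Suppose that
$$F_i=\pi e_r+\lambda_i\mathbf n+R_i,\qquad c_1\lambda_1+c_2\lambda_2=0,$$
with $\pi,\lambda_i$ bounded and compactly supported in $y>0$. Then there is a sequence of fast steps starting from $\rho$ whose costs tend to $\int\|R\|_c\,dt$. At the initial and final times, for any state $(\rho^*,U^*)$, these steps satisfy
$$\|U-U^*\|\to\|W-U^*\|_c,\qquad \|\rho-\rho^*\|_1\to\sum_i\int c_i|\rho_i-\rho^*|\,dy .$$

*Proof.* By approximation we may take $\pi$ and $\Gamma_i$ smooth.

Introduce a label $\alpha\in\mathbb R/\mathbb Z$. Take disjoint closed arcs $I_1,I_2$ and smooth probability densities $\gamma_i$ supported in $I_i$. Take a smooth $\chi(\alpha)$ equal to $1$ on $I_1$ and $0$ on $I_2$. Let layer $\alpha$ move with $\dot y=u=\chi u_1+(1-\chi)u_2$, and let $e>0$ solve $\partial_te+\partial_y(eu)=0$ with $e(0)=1$. For small $\epsilon>0$,
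$$c=(1-\epsilon)(\gamma_1c_1+\gamma_2c_2)+\epsilon e$$
is a positive solution of the same equation. Set
$$\bar c=\int_0^1c\,d\alpha,\qquad Y=\int_0^y\bar c\,dy',\qquad Z=\frac1{\bar c}\int_0^\alpha c\,d\alpha' .$$
The map $(y,\alpha)\mapsto(Y,Z)$ is a diffeomorphism taking the invariant measure $c\,dy\,d\alpha$ to $dY\,dZ$. It is independent of $t$ outside a compact set, and $Y\to y$ smoothly as $\epsilon\to0$.

Lift $\alpha$ and $Z$ to $\mathbb R$. For $N\in\mathbb N$, place the particle $(y,\alpha)$ at
$$r^2/2=Y,\qquad z=h(t,Y)+Z/N.$$
Let it keep its initial density and its initial value of $\Gamma=\chi\Gamma_1+(1-\chi)\Gamma_2$. This defines a smooth incompressible periodic flow.

Let $N\to\infty$ and then $\epsilon\to0$. Particle velocities and inertial forces have uniform bounded limits, equal to $W_i$ and $F_i$ for $\alpha\in I_i$. Locally, these labels carry the measure $c_i\,dy+O(\epsilon)$, and the other labels carry $O(\epsilon)$.

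Let $\lambda=\lambda_i$ for $\alpha\in I_i$, and $\lambda=0$ otherwise. Its mean in $Z$ is $O(\epsilon)$. Hence it is within $O(\epsilon)$ in $L^2$ of $\partial_Zp_1$, for some smooth, compactly supported, $Z$-periodic $p_1(t,Y,Z)$. The pressure
$$p=\int_r^\infty\pi\,dr'-N^{-1}p_1\big(t,r^2/2,N(z-h)\big)$$
has gradient $-\pi e_r-(\partial_Zp_1)\mathbf n+O(1/N)$. In the limit only the residuals $R_i$ remain.

Finally, cancel the axial flux by a flow $k(t)\omega(y)e_z$ supported beyond everything else, with $\int\omega\,dy=1$. Since $\|\omega\|$ can be arbitrarily small, so can the extra cost. ∎

### 4.2. Ejecting a layer

Let $0<\ell<y_1<y_*$ and $y_2\ge2y_*$. Let $S$ be a state with $U_z=0$ on $[y_1-\ell,y_2]$ and $U=0$ on $[y_*,y_2]$. Assume that $\rho$ and $\Gamma$ are smooth on $[y_1-\ell,y_1]$. For $0\le a\le\ell$ put $\rho_A(a)=\rho(y_1-a)$ and $b_A(a)=b(y_1-a)$. Let $b_B=b$ on $(y_1,y_*]$ and $b_B=0$ beyond. Assume
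$$\min b_A>\sup b_B,$$
and define
$$H(a,\zeta)=\int_{y_1}^{\zeta}\frac{b_A(a)-b_B(\xi)}{4(\xi-a)^2}\,d\xi .$$

Let $S'$ be obtained from $S$ as follows. The fluid in $[y_1,y_2]$ moves inward by $\ell$, keeping $\rho$ and $\Gamma$. The fluid at $y_1-a$ moves to $y_2-a$, keeps its density, and gets the purely axial velocity $\sqrt{2H(a,\infty)/\rho_A(a)}$. Nothing else changes.

**Lemma 4.** We have $d(S,S')+d(S',S)\le Cy_2^{-1/2}$, where $C$ depends only on $\ell,y_1,y_*,b_A,b_B$.

*Proof.* After arbitrarily cheap kicks, we may assume that $b_B$ is smooth, and that $U$ is smooth and compactly supported on each of $(0,y_1-\ell)$ and $(y_2,\infty)$. Extend $\rho_A,b_A$ smoothly a little beyond $[0,\ell]$. We pour the layer through the surrounding fluid at a small rate $q$. Constants in $O(\cdot)$ may depend on $y_2$, but $C$ does not.

*The trajectories.* Fix a smooth nondecreasing angle $\psi(s)$, with $\psi=0$ for $s\le1$, $\psi<\pi/2$ for $s<2$, and $\psi=\pi/2$ for $s\ge2$. Choose $\zeta(s)$, smooth for $s\ne0$, such that:

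- $\zeta=y_1+\max(s,0)^2$ for $s$ negative or small;
- $\zeta'>0$ on $(0,1]$, and $\zeta(1)=y_2/2$;
- $\zeta'=c_0y_2\cos\psi$ for $s\ge1$, where the absolute constant $c_0$ makes $\zeta(2)=y_2$.

Put
$$y=\zeta(s)-a,\qquad r=\sqrt{2y},\qquad \sigma=\sqrt{2H(a,\zeta(s))/\rho_A(a)} .$$
Define a flight time $\tau(a,s)$ by $\tau(a,0)=0$ and $\tau_s=\zeta'/(r\sigma\cos\psi)$. This quotient is smooth and positive on $0\le s\le 2$. Indeed, $\sigma$ and $\zeta'$ both vanish to first order at $s=0$, and $\cos\psi$ cancels for $s\ge1$. Extend $\tau$ to $\mathbb R^2$ with $\tau(a,0)=0$, $\tau_s>0$, and $\tau_s=1$ outside a compact set. Set
$$t=a/q+\tau(a,s).$$
For small $q$ we have $t_a\ge 1/(2q)$ and $J:=t_a\zeta'+\tau_s\ge\inf\tau_s>0$. At fixed $y$ we have $dt/ds=J$. Thus $(a,s)$ are global coordinates on the $(t,y)$ plane. We use the time interval $0\le t\le\ell/q$.

Fluid 1 moves with $a$ constant, and fluid 2 moves with $s$ constant. So
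$$D_1=\tau_s^{-1}\partial_s,\qquad D_2=t_a^{-1}\partial_a,\qquad c_1=-\partial_ya=\tau_s/J,\qquad c_2=\partial_y\zeta=1-c_1 .$$
The continuity equations follow from $D_1a=D_2\zeta=0$. Outside the *mixing zone* $0<s<2$ we have $c_2=0$ and $u_1=0$. We cut off $u_2$ away from this zone. At fixed $t$,
$$c_1\,dy\le2q\tau_s\,ds,\qquad c_1\le2q\tau_s/\zeta'.\tag{8}$$

Define $h$ by $h=0$ for $s\le1$ and $h_s=\tau_s\sigma\sin\psi$. Then
$$(D_1r,D_1h)=\sigma(\cos\psi,\sin\psi).$$
Beyond $y_2+O(q)$, the function $h$ is affine in $t$. Cut it off there over a distance $q$, and add $tU_z(y)$ to account for the axial flow already in $S$. Then $D_1^2h=0$ outside the mixing zone.

Fluid 1 carries the values of $\Gamma$ given by $S$. For fluid 2, choose $\Gamma_2$ so that $\rho_2\Gamma_2^2=b_B(\zeta)$, with the sign of $\Gamma(\zeta)$.

The particles of fluid 1 that are already in the mixing zone at $t=0$ carry the wrong $\rho$ and $\Gamma$. They have volume $O(q)$, feel forces $O(1)$, and leave the zone in time $O(1)$. They add $O(\sqrt q)$ to the cost, and we disregard them below.

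*The residual.* Outside the mixing zone, $F_1$ is radial and we take $\pi e_r=F_1$. Inside it,
$$F_2=-b_Br^{-3}e_r+O(q^2),\qquad F_1=-b_Br^{-3}e_r+K,$$
where
$$K=\rho_A(D_1^2r\,e_r+D_1^2h\,e_z)-(b_A-b_B)r^{-3}e_r .$$
Differentiating $\frac12\rho_A\sigma^2=H$ along $D_1$ shows that $K$ is orthogonal to $(D_1r,D_1h)$. In particular $K=0$ for $s\le1$.

For $s\ge1$ we have $C^{-1}\le\sigma\le C$. The vector $\mathbf n$ is orthogonal to $(D_1-D_2)(r,h)=(D_1r,D_1h)+O(q)$. Therefore, throughout the zone,
$$K=\Lambda\mathbf n+O(q),\qquad \Lambda=\rho_AD_1^2h+O(q).$$
Take $\lambda_1=c_2\Lambda$, $\lambda_2=-c_1\Lambda$ and $\pi=-b_Br^{-3}-c_1\Lambda\,\partial_rh$. Then
$$R_1=c_1\Lambda e_z+O(q),\qquad R_2=c_1\Lambda e_z+O(q^2).$$
On $[1,2]$ we have $|\partial_s\sigma|\le Cy_2^{-2}\zeta'$, and so $|\partial_s(\sigma\sin\psi)|\le C\cos\psi$. By (8),
$$\|R\|_c^2\le Cq^2\int_1^2\frac{|\partial_s(\sigma\sin\psi)|^2}{\zeta'}\,ds+O(q^3)\le\frac{Cq^2}{y_2}+O(q^3).$$
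Over the time $\ell/q$, the cost is at most $Cy_2^{-1/2}+O(\sqrt q)$.

The function $\zeta$ is only $C^{1,1}$ at $s=0$. For fixed $q$, and keeping $\tau$, smooth it in a shrinking neighbourhood of $0$ with $\zeta'\ge0$ and $\zeta''$ bounded. There $h=0$, the accelerations stay bounded, and the volume tends to zero. The bound persists, and Lemma 3 applies.

*The endpoints.* The particle $\zeta$ of fluid 2 travels from $\zeta+O(q)$ to $\zeta-\ell+O(q)$. Except for a volume $O(q)$, the particle $a\in[0,\ell]$ of fluid 1 travels from $y_1-a$ to $y_2-a$. As $q\to0$, the initial velocity tends to that of $S$ and the final density tends to that of $S'$. A last kick of size $Cy_2^{-1/2}+o(1)$ removes the swirl $\Gamma/r$ of the ejected layer and adjusts its axial speed. This bounds $d(S,S')$.

For $d(S',S)$, first undo that kick. Then run the same motion backwards, with $h$ replaced by $-h$, assigning the densities at time $\ell/q$. The wrongly assigned particles are those with $a$ within $O(q)$ of $0$ or $\ell$. The estimates are unchanged. ∎

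### 4.3. Only the energy matters

**Proposition 5.** Let $\rho(y)$ be a smooth density. Let $\rho'$ be equimeasurable with $\rho$ on some interval $[0,Y]$, and equal to $\rho$ beyond it. If $U,U'$ are swirls and the states $(\rho,U)$, $(\rho',U')$ have equal energy, then $d\big((\rho,U),(\rho',U')\big)=0$.

*Proof.* A *block* is a finite $y$-interval carrying profiles of $\rho,U_\vartheta,U_z$. We translate blocks freely and write $|\mathsf A|$ for the length of $\mathsf A$. A *word* is a nonempty concatenation of blocks starting at $y=0$. A *slab* is a block with smooth profiles, $U_z=0$, and constant energy density $E=\frac12\rho U_\vartheta^2>0$. On a slab, $b=4yE$.

For words of equal length define
$$d_*(\mathsf W,\mathsf W')=\lim_{L\to\infty}\ \sup_{|\mathsf R|\ge L,\ \mathsf X}\ \max\big\{d(\mathsf{WRX},\mathsf W'\mathsf{RX}),\ d(\mathsf W'\mathsf{RX},\mathsf{WRX})\big\}.$$
Here $\mathsf R$ ranges over blocks at rest and $\mathsf X$ over infinite tails. Then $d_*$ is symmetric and satisfies the triangle inequality. It is at most $M\|U-U'\|$ when the densities agree.

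By Lemma 4 with $b_B=0$, a slab $\mathsf A$ can be ejected or returned,
$$\mathsf{WARX}\longleftrightarrow\mathsf{WR}\mathsf A^{\uparrow}\mathsf X,$$
at a cost that tends to $0$ as $|\mathsf R|\to\infty$, uniformly in $\mathsf R$ and $\mathsf X$. The axial block $\mathsf A^\uparrow$ has the same $\rho$ and $E$ as $\mathsf A$. It does not depend on the position of $\mathsf A$ or on the sign of its swirl. Ejecting and returning $\mathsf A$ shows that its sign can be changed at no cost, and that
$$d_*(\mathsf{WA},\mathsf W'\mathsf A)\le d_*(\mathsf W,\mathsf W').\tag{9}$$

Now consider $\mathsf{WAB}$, where $\mathsf A,\mathsf B$ are slabs with $E_A>E_B$. Fix a large $P$. Split off from $\mathsf R$ an initial part $\mathsf R_0$ with $|\mathsf{WR}_0|=P$. Eject $\mathsf B$ and then $\mathsf A$. Return $\mathsf A$ and then $\mathsf B$ outside $\mathsf R_0$, obtaining $\mathsf{WR}_0\mathsf{AB}$.

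For large $P$ we have $\min b_A>\max b_B$, so Lemma 4 ejects $\mathsf A$ *through* $\mathsf B$. The formula for $H$ gives the new energy density of $\mathsf A$, and conservation of $\Gamma$ gives that of $\mathsf B$. Up to $O(P^{-2})$, they are
$$E_A'=E_A-\frac{E_B|\mathsf B|}P,\qquad E_B'=E_B+\frac{E_B|\mathsf A|}P .$$
A kick of size $O(P^{-2})$ makes these values exact. Call the new slabs $\mathsf A'$ and $\mathsf B'$. Return $\mathsf A'$ just outside $\mathsf B'$, and move both back across $\mathsf R_0$. Every move is reversible, so
$$d_*(\mathsf{WAB},\mathsf{WB}'\mathsf A')=O(P^{-2}),\tag{10}$$
locally uniformly in $E_A>E_B>0$.

Letting $P\to\infty$ gives $d_*(\mathsf{WAB},\mathsf{WBA})=0$. By symmetry and continuity, this holds for all $E_A,E_B>0$. Estimate (10) then says that the energy $e=E_B|\mathsf A||\mathsf B|/P$ can be passed between the two slabs at cost $O(e^2)$. By subdivision, any transfer within the range $E_A>E_B>0$ is free. Transposition and continuity remove the restriction $E_A>E_B$.

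By (9), these conclusions apply to any two adjacent slabs in a row of slabs. We can therefore permute the slabs, choose their signs, and share their total energy in any positive proportions, all at no cost.

To finish, enlarge $Y$ and cut $[0,Y]$ into $n$ equal intervals. Approximate $(\rho,U)$ by a state with density $\rho$ that is at rest on the first interval and beyond $Y$, and is a slab on each other interval. Sorting intervals by their averages shows that a permutation of these slabs approximates $\rho'$ in $L^1$. With suitable energies and signs, it also approximates $U'$ in $L^2$. Now use (7). ∎

## 5. Gaining energy

The next lemma shows that small $z$-dependent errors in the density do not spoil a slow step. This needs an argument, because $\int\|\nabla^2\rho\|\,dt$ is not controlled by the $L^2$ size of the error. We first sort the error into a regular form.

**Lemma 6.** Let $\rho(y)$ be a density that is smooth on $\{y<Y\}$, and let $\bar\rho(t)$ be its diffusion. Let $\bar U(t,y)$, $0\le t\le\tau$, be a smooth swirl compactly supported in $\{y<Y\}$. Then
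$$d\big((\rho,\bar U(0)),(\bar\rho(\tau),\bar U(\tau))\big)\le\int_0^\tau\|\mathcal L_{\bar\rho}\bar U\|\,dt .$$

*Proof.* Put $\bar G=\bar\rho^{1/2}\bar U$. Choose a smooth $G=g(r)e_\vartheta$, close to $\bar G(0)$ in $L^2$, and supported in the interior of a compact $y$-interval $I\subset(0,Y)$ of rational length. Let $\tilde\rho$ be a smooth density with $\|\tilde\rho-\rho\|_1<\delta^2$. Constants $C$ may depend on $\rho$ and $G$. Constants $\tilde C$ may also depend on $\tilde\rho$.

*Sorting.* In the coordinates $(y,z)$, tile $I\times\mathbb R/\mathbb Z$ by boxes of side $\delta$. Tile each box by $n^2$ squares of side $\eta=\delta/n$. In each box, permute the squares so that the values of $\tilde\rho$ at their centres increase in lexicographic order. Every permutation of an $n\times n$ grid is a product of $3n$ rounds of disjoint transpositions of neighbours [ACG].

We realise a transposition by a half-turn of the rectangle formed by the two squares. Identify this rectangle with $[0,\pi]^2$ and put $\Psi=\sin x_1\sin x_2$. The orbits of $\nabla^\perp\Psi$ have period $T(\Psi)\le C\log(2/\Psi)$, with $|T'|\le C/\Psi$. The time-one map of $\frac12T(\Psi)\nabla^\perp\Psi$ is the half-turn. Cut this field off smoothly where $\Psi<\gamma$. Its $L^2$ norm stays bounded. Its time-one map has Lipschitz constant at most $C\gamma^{-C}$, as does the inverse, and equals the half-turn outside an area $C\sqrt\gamma$.

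Combining the rounds gives a smooth poloidal field $u$ that preserves each box, with $\int\|u\|\,dt\le Cn\eta=C\delta$. Consider the fast step
$$U=\epsilon u(\epsilon t)+\varrho^{-1/2}G,\qquad p=-\int_r^\infty g^2\,\frac{dr'}{r'},$$
where $\varrho$ is the transport of $\tilde\rho$. Its residual is
$$\epsilon\,\varrho^{1/2}r^{-1}\big(u\cdot\nabla(rg)\big)e_\vartheta+O(\epsilon^2).$$
For small $\epsilon$ it costs at most $C\delta$. The final density $\rho_s$ satisfies $\|\rho_s-\rho\|_1\le C\delta$.

*Regularity of the sorted density.* For a function $F$ on $I\times\mathbb R/\mathbb Z$, extended by zero, let $\omega_F$ be its $L^2$ modulus of continuity. Put $[F]=\int_0^1\omega_F(s)\,ds/s$. Suppose $|F|\le M$, $\|F\|\le\alpha\le1$, and the total variation of $F$ is at most $\Lambda$, with $\Lambda\ge1$. Then $\omega_F(s)\le\min(2\alpha,C\sqrt{\Lambda s})$, so
$$[F]\le C\alpha\log(2\Lambda/\alpha).$$

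Let $\rho_e$ be the result of applying the exact half-turns to $\tilde\rho$. Let $\rho_c$ be constant on each square, equal to the central value of $\rho_e$. In each box, $\rho_c$ is monotone in both variables. For small $\eta$ we obtain the following bounds.

| $F$ | $\alpha$ | $\Lambda$ |
|---|---|---|
| $\rho_c-\rho$ | $C\delta$ | $C/\delta$ |
| $\rho_e-\rho_c$ | $\tilde C\eta$ | $\tilde C/\eta$ |
| $\rho_s-\rho_e$ | $C\sqrt n\,\gamma^{1/4}$ | $\tilde C\eta^{-1}\gamma^{-Cn}$ |

Choosing $\eta$ small and then $\gamma$ small gives $[\rho_s-\rho]\le C\delta\log(1/\delta)$.

*The initial layer.* Let $\varrho(t)$ now be the diffusion of $\rho_s$. Perform the slow step with $G$ for a short time $t_0$. On the support of $G$,
$$|\mathcal L_\varrho(\varrho^{-1/2}G)|\le C(1+|\nabla^2\varrho|+|\nabla\varrho|^2).$$
Let $\chi$ be a cutoff supported in $I$ and equal to $1$ near that support. Put $F=\rho_s-\rho$. For fixed $t\le t_0$, let $\phi$ be $\rho$ plus the mollification of $F$ at scale $\sqrt t$. Testing the diffusion equation with $\chi^2(\varrho-\phi)$ gives
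$$\int_0^{2t}\|\chi\nabla\varrho\|^2\le C\big(\|\chi(\rho_s-\phi)\|^2+t\|\chi\nabla\phi\|^2+t\big)\le C\big(\omega_F(\sqrt t)^2+t\big).$$
By (P2), $|\nabla\varrho(t)|\le Ct^{-1/2}$. The Caccioppoli inequality for the differentiated equation therefore gives
$$\int_t^{2t}\!\!\int_{\operatorname{supp}G}\big(|\nabla^2\varrho|^2+|\nabla\varrho|^4\big)\le\frac Ct\int_{t/2}^{2t}\|\chi\nabla\varrho\|^2 .$$
So the cost on $[t,2t]$ is at most $C(\omega_F(\sqrt t)+\sqrt t)$. Summing over dyadic $t$, the cost on $[0,t_0]$ is at most $C([F]+\sqrt{t_0})$.

*The remaining time.* At $t_0$, kick from $G$ to $\bar G(t_0)$, and then perform the slow step with $\bar G$. By (P1), $\|\varrho-\bar\rho\|_1\le C\delta$. By (P2) and interpolation, $\varrho\to\bar\rho$ in $C^2_{\rm loc}$ as $\delta\to0$, uniformly on $[t_0,\tau]$ and in $\tilde\rho$. The cost of this step thus tends to $\int_{t_0}^\tau\|\mathcal L_{\bar\rho}\bar U\|\,dt$.

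Choose first $G$, then $t_0$, then $\delta$. All other costs, including the initial and final kicks, are then arbitrarily small. ∎

From now until the end of Section 6 assume (3). Choose $m<\rho_-<\rho_+<M$ with
$$\beta(\rho_+)-\beta(\rho_-)>2\mu(\rho_+).$$
Fix a smooth nondecreasing density $\rho^0(y)$, equal to $\rho_-$ near $0$ and to $\rho_+$ for $y\ge1$.

**Proposition 7.** For every swirl $U(y)\in L^2$, we have $d\big((\rho^0,0),(\rho^0,U)\big)=0$.

*Proof.* Consider the Rankine vortex $\min(r,1/r)e_\vartheta$, with density $\rho_-$ for $r<1$ and $\rho_+$ for $r>1$. Its gradient is antisymmetric for $r<1$ and symmetric for $r>1$, with norm $1$ on each region. Hence
$$Q=\beta(\rho_-)+2\mu(\rho_+)-\beta(\rho_+)<0.$$
By approximation, $Q_{\rho_*}(U_*)<0$ for some smooth compactly supported swirl $U_*$ and some smooth density $\rho_*(y)\in[\rho_-,\rho_+]$ with $\rho_*'>0$.

Let $\hat\rho$ be the diffusion of $\rho_*$. Solve $\mathcal L_{\hat\rho}\hat U=0$ on $\mathbb R^2$ with $\hat U(0)=U_*$. On solenoidal fields, $\mathcal L_{\hat\rho}$ is $\hat\rho\,\partial_t-\mu\Delta$ plus first-order terms with smooth bounded coefficients. This linear parabolic system is $O(2)$-invariant, so its solution is a swirl, and it lies in every $H^k$. By (6), at some small time $\tau>0$ the energy has been multiplied by a factor $\lambda^2>1$. Let $\hat U_R$ be $\hat U$ cut off at radius $R$. Then $\int_0^\tau\|\mathcal L_{\hat\rho}\hat U_R\|\,dt\to0$ as $R\to\infty$.

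We run this solution at a small scale $\ell$. Since $\rho^0$ is Lipschitz, its distribution on $[0,1]$ dominates a positive multiple of Lebesgue measure on $[\rho_-,\rho_+]$. It therefore dominates the distribution of $\rho_*(y/\ell^2)$ on $[0,\Lambda_\ell\ell^2]$, if $\Lambda_\ell\to\infty$ slowly enough as $\ell\to0$. Define $\rho_\ell$ to be $\rho_*(y/\ell^2)$ on that interval, the increasing arrangement of the remaining values on the rest of $[0,1]$, and $\rho_+$ beyond. Then $\rho_\ell$ is a rearrangement of $\rho^0$, and $\|\rho_\ell-\rho^0\|_1\to0$.

Let $U\neq0$. Put $U_\ell(t,x)=c\,\ell^{-1}\hat U_R(t/\ell^2,x/\ell)$, with $c$ chosen so that $(\rho_\ell,U_\ell(0))$ has the energy of $(\rho^0,U)$. Apart from the bounded factor $c$, this two-dimensional rescaling preserves energy and cost. We make three moves.

1. Proposition 5 leads from $(\rho^0,U)$ to $(\rho_\ell,U_\ell(0))$ at no cost.
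2. Lemma 6 follows $U_\ell$ for the time $\tau\ell^2$. Let $\ell\to0$ and then $R\to\infty$. By (P3), the cost tends to $0$ and the energy ratio tends to $\lambda^2$. The final density is smooth, and tends to $\rho^0$ in $L^1$ by (P1).
3. Proposition 5 changes the final velocity into the positive multiple of $U$ with the same energy.

By (7), $d((\rho^0,U),(\rho^0,\lambda U))=0$. Iterating, and starting with one kick, we get $d((\rho^0,0),(\rho^0,U))\le M\lambda^{-k}\|U\|$ for every $k$. ∎

## 6. Proof of Theorem 1

By scaling, take $\Omega$ to be the unit ball. We prescribe axisymmetric $v$ and $p$, solve (1) for $\rho$, and define $f$ by (2). In this section *cost* means
$$\int\|\mathcal L_\rho v+\rho\, v\cdot\nabla v+\nabla p\|_{L^2(\Omega)}\,dt .$$
The term $\operatorname{div}\mathcal K$ is estimated separately at the end. Rescaling lengths by $s$, times by $s^2$ and velocities by $1/s$ preserves the equations. It multiplies both $\|v\|_{L^2}$ and the cost by $s^{1/2}$.

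### 6.1. Carrying the density contrast to small scales

The unit cell $\{0<r<1,\ 0<z<1\}$ is a rectangle in $(y,z)$. Fix disjoint closed discs $R_-,R_+$ in it. The *cells of level $j$* are its images under $x\mapsto2^{-j}(x+ie_z)$, $i\in\mathbb Z$. Each has its own copies of $R_\pm$ and contains two cells of level $j+1$, its children. A cell is *charged* if $\rho\le\rho_-$ on its $R_-$ and $\rho\ge\rho_+$ on its $R_+$.

Each child's copy of $R_\pm$ has one eighth of the area of $R_\pm$. Finitely many disjoint smooth closed discs can be moved onto any others of the same areas by a compactly supported area-preserving isotopy. So there is a smooth solenoidal poloidal field $u_0$, compactly supported in the unit cell and in $0<t<1$, with this property: under its time-one map, the image of the interior of $R_\pm$ contains both children's copies of $R_\pm$. To *split* a cell of level $j$, we run $j^2u_0(j^2t)$, rescaled to that cell. This takes time $j^{-2}4^{-j}$.

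Splitting loses little contrast. In cell units, suppose $\rho\le\alpha$ on $R_-$. Let $\chi\ge0$ be smooth, equal to $1$ outside $R_-$ and to $0$ on the preimages of the children's copies. Let $\chi_t$ be its transport. Then $\alpha+(M-m)\chi_t+Ct$ is a supersolution, so finally $\rho\le\alpha+Cj^{-2}$ on the children's copies. The same argument applies to $R_+$. If the cell first waits at rest for a time $\epsilon4^{-j}$, the additional loss is at most $C\epsilon$.

The construction proceeds in stages $j\ge j_0=3k_0$. At the start of stage $j$, all cells of level $j$ in $0<z<2^{-\lceil j/3\rceil}$ will be charged. Stage $j$ consists of:

1. for certain selected values $j=3k$, an *episode* in $\Sigma_k=\{r<2^{-j},\ 2^{-k-1}<z<2^{-k}\}$, described below;
2. the splitting of all cells of level $j$ in $0<z<2^{-\lceil (j+1)/3\rceil}$.

Put $\mathcal N=|\nabla\rho|+|\nabla^2\rho|^{1/2}$. Throughout stage $j$ we shall have
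$$\mathcal N\le Cj^22^j.\tag{11}$$
For the splitting flows this is (P2) with $\lambda=j^22^j$.

### 6.2. One episode

**Lemma 8.** Let $0<\epsilon<1$, and let $j=3k$ be large enough. Suppose the cells of level $j$ in $\Sigma_k$ are charged at the start of stage $j$. Then there is a smooth velocity supported in $\Sigma_k$, starting from rest, with the following properties.

- After an episode lasting at most $\epsilon4^{-j}$, it is a swirl with $\|v\|_{L^2}\ge1$.
- It remains such a swirl for a further time $4^{-j}/j$, whatever axisymmetric motion then takes place outside $\Sigma_k$.
- Its total cost is at most $\epsilon$, and (11) is preserved.

*Proof.* *The program.* Fix a smooth compactly supported swirl $G(y)$ with $\|G\|^2=M$. Apply Proposition 7 with $U=(\rho^0)^{-1/2}G$. For a small $t_1>0$, we obtain a program of cost less than $\epsilon/20$ that starts at rest from the diffusion of $\rho^0$ at time $t_1$. By appending a small kick and a short slow step, we may assume that it ends with a slow step using $G$. Merge consecutive kicks, and fix this program.

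We use it at scale $s=2^{-j}/n$, with an integer $n$ chosen below. In these units, after a translation, $\Sigma_k=\{r<n,\ 0<z<L\}$ with $L=n2^{2k-1}$. Put $A=2^{(k+1)/2}$. Then
$$A^2Ls=1,\qquad A\to\infty,\qquad A/\sqrt L\to0\quad(k\to\infty).$$
Let $\chi(z)$ be supported in $(1,L-1)$ and equal to $1$ on $[2,L-2]$, with fixed profiles at the ends.

After a loading step, described last, we wait for the time $t_1$. We then execute the program as follows.

- In a fast step, use the velocity $AU(At)$ and the pressure $A^2p(At)$. Multiply the stream function, the swirl and the pressure by $\chi$. The stream function has compact support in $r$ because the axial flux is zero.
- In a slow step, use $v=A\chi\rho^{-1/2}g\,e_\vartheta$, where $\rho$ is the actual density. Use the pressure $-A^2\chi^2\int_r^\infty g^2\,dr'/r'$. There is no circularity, since swirls do not affect $\rho$.

*Comparison of densities.* By (P2), after the wait all derivatives of $\rho$ are bounded independently of the loading, $n$ and $k$. By (P2) and (P4), such bounds persist during the program when $A$ is large.

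Given $\epsilon'>0$, there are $\Lambda$ and $\eta$ with the following property. Suppose that, at the start of the wait, the averages of $\rho-\rho^0$ are at most $\eta$ in absolute value on all squares of an $\eta$-grid in $\{y<\Lambda,\ 0<z<L\}$. Then for large $A$, at every time of the program, $\rho$ is $\epsilon'$-close in $C^2$ to the program's density on the part of the support of $v$ where $\Lambda\le z\le L-\Lambda$.

Indeed, otherwise take counterexamples with $\Lambda,A\to\infty$ and $\eta\to0$, and translate them by integers in $z$. Their initial densities tend weakly-$*$ to $\rho^0$. Applying (P3) to the wait and the slow steps, and (P4) to the fast steps, gives a contradiction.

*The cost.* Where $\chi=1$, the residual in a fast step is
$$A^2\big[\rho(\partial_tU+U\cdot\nabla U)+\nabla p\big]+O(A),$$
and the step lasts $O(1/A)$. In a slow step the residual is $A\mathcal L_\rho(\rho^{-1/2}ge_\vartheta)$. Near the two ends it is $O(A^2)$.

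Smooth the finitely many jumps of $v$ by a partition of unity in time. As the transition intervals shrink, the density converges in every spatial $C^k$ norm, and each transition costs at most $M$ times the $L^2$ norm of the jump, plus $o(1)$. In the original units the total cost is thus at most
$$s^{1/2}\Big[\sqrt{2\pi L}\,A\Big(\frac\epsilon{20}+C\epsilon'+\frac CA\Big)+C_\Lambda A^2\Big].$$
This is less than $\epsilon/2$ if $\epsilon'$ is small and $k$ is large.

Afterwards, keep $v=A\chi\rho^{-1/2}G$. In the original units, $\|v\|^2_{L^2}\ge2\pi(L-4)A^2s\ge1$. In the rescaled units, its support is at distance at least $1$ from the complement of $\Sigma_k$, once $n$ is large. By (P2), its residual is then at most $C(A\sqrt L+A^2)$ in $L^2$. The further time is $n^2/j$ in these units. So the additional cost tends to $0$ as $k\to\infty$ with $n$ fixed.

*Loading.* It remains to produce the required averages. With $\Lambda$ and $\eta$ fixed, choose $n$ so large that the wait and the program together last less than $\frac12\epsilon4^{-j}$. Require also that, in each cell, the region to be filled has much smaller area than $R_\pm$.

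Work in cell units, and tile the cell by tiny squares that refine the given grid. The mean of $\rho$ is at most $\rho_-$ on squares inside $R_-$, and at least $\rho_+$ on squares inside $R_+$. Fill a grid element with light squares, and replace them one at a time by heavy ones. Some mixture has average within $\eta/2$ of the desired value, which lies in $[\rho_-,\rho_+]$. Hence some permutation of the tiny squares produces all the desired averages.

The half-turns of Lemma 6 realise this permutation, outside a set of arbitrarily small area, by a smooth flow $\Phi_t$ supported in the cell. Run that flow in a short time $t_2$. For a smooth test function $\phi$, equation (1) shows that $\int\rho\,(\phi\circ\Phi_t^{-1})$ changes by $O(t_2)$. So diffusion does not spoil the averages if $t_2$ is small.

There are only finitely many permutations. Therefore $t_2<\epsilon/2$ and the bounds on the loading flows can be chosen independently of the cell, of $\rho$ and of $k$. For large $j$, (P2) gives (11) during the loading and the wait. Loading all cells at once then costs at most $C_\epsilon j^22^{-k/2}$, which tends to $0$.

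During the program, $\mathcal N\le C_\epsilon/s\le j^22^j$ for large $j$. The program ends with a slow step of fixed positive length, so (P2) gives (11) again afterwards. ∎

### 6.3. Conclusion

Let $\rho(0)$ be constant outside the cells of level $j_0$ in $0<z<2^{-k_0}$. In each of these cells, use a rescaled copy of one smooth profile that equals $m$ on $R_-$ and $M$ on $R_+$. Then $\|\nabla\rho(0)\|_{L^2}^2\le C2^{-k_0}$.

Choose $\epsilon_i>0$ with small sum. Select $k_1<k_2<\cdots$, with $k_i\ge2k_{i-1}$, so large that Lemma 8 applies with $\epsilon_i$ at level $3k_i$. The total loss of contrast is at most $C\sum_{j\ge j_0}j^{-2}+C\sum\epsilon_i$. We make it smaller than $\min(\rho_--m,M-\rho_+)$. All cells that we use are then charged.

Stage $j$ lasts between $j^{-2}4^{-j}$ and $2\cdot4^{-j}$, so the total time is $T\le C4^{-j_0}$. After an episode of level $j$, the remaining time is less than $4^{-j}/j$. We therefore keep each swirl from Lemma 8 until time $T$. These swirls have disjoint supports, which are also disjoint from all later motions. Hence $\|v(t)\|^2_{L^2}\ge i$ at all times after the $i$-th episode, and $\|v(t)\|_{L^2}\to\infty$.

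Only finitely many stages begin before any $t<T$, and $\rho(0)$ is constant near $\partial\Omega$. So the solution is smooth on $[0,T)\times\overline\Omega$.

It remains to bound the force. The episodes and their swirls cost at most $\sum\epsilon_i$. By (11), splitting at level $j$ has residual at most $Cj^42^{3j}$, on a volume $C2^{-7j/3}$, for a time $j^{-2}4^{-j}$. It costs at most $Cj^22^{-j/6}$.

Finally, $|\operatorname{div}\mathcal K(\rho)|\le C\mathcal N^3$. Put $D(x)=r+|z|^3$. The poloidal velocity of stage $i$ is supported in $\{D\le2^{1-i}\}$, and $\nabla\rho(0)$ is supported in this set for $i=j_0$.

Take a time in stage $j$ and a point $x$ with $D(x)\ge2^{4-j}$. Let $i\le j-2$ be the least integer with $2^{1-i}\le D(x)/2$. Stages $i$ and later act at distance at least $cD(x)$ from $x$. If $i>j_0$, then stage $i$ is complete and has lasted at least $cD(x)^2/j^2$. If $i\le j_0$, the datum is constant near $x$. In both cases (P2) gives $\mathcal N\le Cj/D(x)$. Together with (11), this yields
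$$\mathcal N\le\frac{Cj^2}{2^{-j}+D(x)}\qquad\text{during stage }j .$$
The set $\{D\le t\}$ has volume at most $Ct^{7/3}$, so $\|\mathcal N^3\|_{L^2}\le Cj^62^{11j/6}$. Altogether,
$$\int_0^T\|f\|_{L^2}\,dt\le C\sum_i\epsilon_i+C\sum_{j\ge j_0}j^62^{-j/6},$$
which is as small as we wish. ∎

## 7. Proof of Theorem 2

We first prove (5) for regular solutions. The computation is a variant of the entropy computations in [BGZ].

Put $k=1-2c>0$ and $W=\nabla\varphi(\rho)$. Then $\rho W=\nabla\beta$ and $\mathcal K=k\rho\,W\otimes W$. By (6),
$$\frac d{dt}\int\frac{\rho|v|^2}2+Q_\rho(v)=k\int\rho\,W\otimes W:\nabla v+\int\rho f\cdot v.\tag{12}$$
Since $0\le\beta<2\mu$ on $[m,M]$, Korn's identity gives $Q_\rho(v)\ge c_1\|\nabla v\|_{L^2}^2$.

The mass equation gives $(\partial_t+V\cdot\nabla)\varphi=\beta'\Delta\varphi$, where $V=v-W$. Take the gradient and test with $\rho W$:
$$\frac d{dt}\int\frac{\rho|W|^2}2=-\int\rho\beta'(\Delta\varphi)^2+\int\nabla\beta\cdot(\nabla^2\varphi\,W-W\Delta\varphi)-\int\rho\,W\otimes W:\nabla v .$$
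Since $\operatorname{div}(\nabla^2\varphi\,W-W\Delta\varphi)=|\nabla^2\varphi|^2-(\Delta\varphi)^2$, this becomes
$$\frac d{dt}\int\frac{\rho|W|^2}2+\int\Big[\beta|\nabla^2\varphi|^2+(\rho\beta'-\beta)(\Delta\varphi)^2\Big]=-\int\rho\,W\otimes W:\nabla v+\int_{\partial\Omega}\beta\,\nabla^2\varphi(\nu,W).\tag{13}$$
We have $|\nabla^2\varphi|^2\ge\frac13(\Delta\varphi)^2$. By (4), the bracket is therefore at least $c_2(\Delta\varphi)^2$.

Differentiating $W\cdot\nu=0$ tangentially gives $|\nabla^2\varphi(\nu,W)|\le C|W|^2$ on $\partial\Omega$. By the trace inequality and the Neumann $H^2$ estimate, the boundary term is at most $\frac{c_2}2\|\Delta\varphi\|_{L^2}^2+C\|\nabla\rho\|_{L^2}^2$. Testing (1) with $\rho$ minus its mean gives $\int_0^T\|\nabla\rho\|_{L^2}^2\le C\|\nabla\rho_0\|_{L^2}^2$.

Add $k$ times (13) to (12). The terms containing $W\otimes W$ cancel. Moreover $\|W\|_{L^4}^2\le C\|\nabla^2\varphi\|_{L^2}$, because $\varphi(\rho)$ is bounded and satisfies the Neumann condition. Hence $\|\nabla^2\rho\|_{L^2}\le C\|\Delta\varphi\|_{L^2}$, and (5) follows.

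For existence we use the usual semi-Galerkin scheme. Regularise $\rho_0$ by the Neumann heat flow, and mollify $f$. Choose a sequence in $C^\infty_{c,\sigma}(\Omega)$ whose span is dense in that space for the $C^1$ norm. Seek $v_n$ in the span of its first $n$ elements, solve (1) exactly for $\rho_n$, and test (2) against that span. A fixed-point argument gives a local solution. The proof of (5) uses only (1) and the test function $v_n$. So (5) holds uniformly in $n$, and the approximations are global.

The derivatives $\partial_t\rho_n$ are bounded in $L^2_tL^{3/2}_x$. By the Aubin–Lions lemma, along a subsequence, $\rho_n\to\rho$ in $L^2_tH^1_x$ and $v_n\rightharpoonup v$ in $L^2_tH^1_x$, on every bounded time interval.

For each basis field $\phi$, the functions $t\mapsto\int\rho_nv_n\cdot\phi$ are equicontinuous. Since $\rho_nv_n$ is bounded in $L^\infty_tL^2_x$, it follows that $\rho_nv_n\to\rho v$ strongly in $L^2(0,T;(H^1_{0,\sigma})')$. Therefore $\iint\rho_n|v_n|^2\to\iint\rho|v|^2$, and $v_n\to v$ strongly in $L^2_{t,x}$.

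These convergences allow us to pass to the limit in (1), and in the conservative form of (2) with its initial condition. Estimate (5) follows by lower semicontinuity. ∎

The Corollary follows by taking $\beta=\theta(\rho-m)$ and $\beta=\kappa\log(\rho/m)$. In the first case the second inequality in (4) always holds. In the second case it reads $\log(M/m)<\frac32$.

## References

[ACG] N. Alon, F. R. K. Chung, R. L. Graham, Routing permutations on graphs via matchings, *SIAM J. Discrete Math.* 7 (1994).

[AKM] S. N. Antontsev, A. V. Kazhikhov, V. N. Monakhov, *Boundary Value Problems in Mechanics of Nonhomogeneous Fluids*, North-Holland, 1990.

[BdV] H. Beirão da Veiga, Diffusion on viscous fluids. Existence and asymptotic properties of solutions, *Ann. Scuola Norm. Sup. Pisa* 10 (1983).

[Br] Y. Brenier, Generalized solutions and hydrostatic approximation of the Euler equations, *Physica D* 237 (2008).

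[BES] D. Bresch, E. H. Essoufi, M. Sy, Effect of density dependent viscosities on multiphasic incompressible fluid models, *J. Math. Fluid Mech.* 9 (2007).

[BGZ] D. Bresch, V. Giovangigli, E. Zatorska, Two-velocity hydrodynamics in fluid mechanics: Part I. Well posedness for zero Mach number systems, *J. Math. Pures Appl.* 104 (2015); arXiv:1411.5482.

[DL] R. Danchin, X. Liao, On the well-posedness of the full low-Mach number limit system in general critical Besov spaces, arXiv:1202.0016.

[KSo] E. Kacedan, K. Soga, Existence of global weak solutions of inhomogeneous incompressible Navier–Stokes equations with mass diffusion, arXiv:2303.08679.

[KS] A. V. Kazhikhov, Sh. Smagulov, The correctness of boundary-value problems in a diffusion model of an inhomogeneous liquid, *Soviet Phys. Dokl.* 22 (1977).

[LSU] O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, *Linear and Quasi-linear Equations of Parabolic Type*, AMS, 1968.

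[LR] Z. Lei, X. Ren, A simplified proof of finite-time blowup of Navier–Stokes with smooth forcing, arXiv:2611.41379.

[Li] X. Liao, A global existence result for a zero Mach number system, arXiv:1403.3154.

[L] P.-L. Lions, *Mathematical Topics in Fluid Mechanics, Vol. 2*, Oxford, 1998.

[Se] P. Secchi, On the motion of viscous fluids in the presence of diffusion, *SIAM J. Math. Anal.* 19 (1988).

[Sh1] A. Shnirelman, The geometry of the group of diffeomorphisms and the dynamics of an ideal incompressible fluid, *Math. USSR Sbornik* 56 (1987).

[Sh2] A. Shnirelman, On the $L^2$-instability and $L^2$-controllability of steady flows of an ideal incompressible fluid, arXiv:math/0003233.

[Z] J. Zhang, Global existence of strong solutions and Serrin-type blowup criterion for 3D combustion model in bounded domains, arXiv:2302.06270.
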